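\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Hh}{\dot H^{1/2}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1\,|\,#2\rangle}
\begin{document}

\begin{center}
{\Large\bf The optimal class of initial data for the\\ Benjamin-Ono equation on the circle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} {\small We show that the Benjamin-Ono solutions issued from the mollifications of a real periodic distribution converge, locally uniformly in time, if and only if this distribution lies in $H^{-1/2}+L^1$ and its Lax form is bounded below. We also identify the largest Banach space of data to which the solution map extends continuously, and we prove global well-posedness in a space strictly larger than the space $H^{-1/2,\sqrt{\log}}$ of G\'erard and Topalov. The main tool is a gauge transform after which the equation is globally well-posed at the scaling-critical regularity.}

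\section{Introduction, main results and notations}

\subsection{Introduction}
We consider real-valued solutions of
$$
\partial_t u=\partial_x\bigl(|D|u-u^2\bigr),\qquad u(0)=u_0,\qquad (t,x)\in\R\times\T, \leqno{\rm (BO)}
$$
where $\T=\R/2\pi\mathbb Z$ and $D=-i\partial_x$. The function $v=2u(-t,x)$ then solves $v_t+\mathcal Hv_{xx}-vv_x=0$, with $\mathcal H$ the Hilbert transform, which is the normalization of \cite{M1}.

The equation describes long internal waves in a deep fluid \cite{Be}. Smooth data give unique global smooth solutions \cite{ABFS}. With the gauge transform of Tao \cite{T}, global well-posedness was obtained in $H^1(\T)$ by Molinet and Ribaud \cite{MR}, and then in the energy space $H^{1/2}(\T)$ and in $L^2(\T)$ by Molinet \cite{M1,M2}. G\'erard, Kappeler and Topalov \cite{GKT} used the Birkhoff coordinates of \cite{GK} to reach $H^s(\T)$, $s>-1/2$, and proved ill-posedness in the scaling-critical space $H^{-1/2}(\T)$. Killip, Laurens and Vi\c san \cite{KLV} gave another proof of well-posedness, which also covers the line. The best result known to us is that of G\'erard and Topalov \cite{GT}: (BO) is globally well-posed in the space $H^{-1/2,\sqrt{\log}}$ defined by
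$$
\sum_n \frac{\log(2+|n|)}{1+|n|}\,|\hat u(n)|^2<\infty .
$$
Below $L^2$, in these works as in the present one, a solution is a limit of smooth solutions.

Our purpose is to go beyond this space, and to replace sufficient conditions on $u_0$ by conditions that are necessary and sufficient. To do so we take the logarithm of the ground state of the Lax operator as a new unknown.

\subsection{Notations}
The measure $dx$ on $\T$ has total mass one. We write $(u,\chi)$ for the corresponding pairing between distributions and test functions, $\ip fg=\int f\bar g$, and $\|f\|=\|f\|_{L^2}$. We set $\|f\|_{H^s}^2=\sum(1+|n|)^{2s}|\hat f(n)|^2$ and $\|f\|_{\Hh}^2=\sum|n||\hat f(n)|^2$. The space $\Hh$ consists of the real functions of $H^{1/2}$ with mean zero. The projection on the modes $2^j\le|n|<2^{j+1}$, $j\ge0$, is $\Delta_j$. Spaces $C(\R;\cdot)$ carry the topology of uniform convergence on bounded intervals.

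Let $\Pi$ be the projection on the modes $n\ge0$ and $L^2_+=\Pi L^2$. Let $\cP$ be the space of polynomials in $z=e^{ix}$, and $S$ the multiplication by $z$ on $L^2_+$. The \emph{Lax form} of a real distribution $u$ and its lower bound are
$$
q_u(f)=\ip{Df}{f}-(u,|f|^2),\qquad \lambda(u)=\inf\{q_u(f):\ f\in\cP,\ \|f\|=1\}\ge-\infty .
$$
The domain of $q_u$ is $\cP$, but the formula makes sense for all smooth $f\in L^2_+$. Clearly
\begin{equation}\label{shift}
q_u(Sf)=q_u(f)+\|f\|^2 .
\end{equation}

We use three spaces of real distributions. The first is $Z=H^{-1/2}+L^1$. The second, $X$, is the closure of $C^\infty$ for the norm
$$
\|u\|_X=\sup\{|(u,f\bar g)|:\ f,g\in\cP,\ \|f\|_{H^{1/2}}=\|g\|_{H^{1/2}}=1\}.
$$
Taking $f=1$ shows that $X\subset H^{-1/2}$. For the third, put for $\mu,\kappa\ge2$
$$
b_u(\mu)=\sum_n\frac{|\hat u(n)|^2}{|n|+\mu},\qquad [u]_\kappa^2=\sup_{\mu\ge\kappa}\,b_u(\mu)\log\mu ,
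$$
and let $Y=\{u:\ [u]_\kappa\to0 \text{ as }\kappa\to\infty\}$, with the norm $[u]_2$. Splitting the sum at $|n|=\sqrt\mu$, one sees that
$$
u\in Y\iff \sum_{|n|\ge N}\frac{|\hat u(n)|^2}{|n|}=o\Bigl(\frac1{\log N}\Bigr),
$$
and that
\begin{equation}\label{Ynorm}
\|u\|_Y^2\sim|\hat u(0)|^2+\sup_{J\ge0}\,(J+1)\sum_{j\ge J}2^{-j}\|\Delta_ju\|^2 .
\end{equation}

A \emph{space of data} is a real Banach space $B$ with continuous inclusions $C^\infty\subset B\subset\cD'$, in which $C^\infty$ is dense. A \emph{mollifier} is a continuous family $(\rho_\e)_{0<\e\le1}$ in $C^\infty(\T)$ of even nonnegative functions of integral one, which tends to the Dirac mass as $\e\to0$.

\subsection{Main results}

\begin{theorem}\label{main}
Let $u_0$ be any real distribution on $\T$, let $(\rho_\e)$ be a mollifier, and let $u^\e$ be the solution of (BO) with datum $\rho_\e*u_0$. The following are equivalent.
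\begin{itemize}
\item[(i)] $u^\e$ converges in $C(\R;\cD')$ as $\e\to0$.
\item[(ii)] $u_0\in H^{-1/2}+L^1$ and $\lambda(u_0)>-\infty$.
\item[(iii)] The form $q_{u_0}$ is bounded below and closable in $L^2_+$.
\end{itemize}
In that case $u^\e$ converges in $C(\R;Z)$. The limit does not depend on the mollifier, and it is bounded in $Z$ uniformly in $t\in\R$.
\end{theorem}

The second result describes all the Banach spaces of data on which continuous dependence holds.

\begin{theorem}\label{thX}
Let $B$ be a space of data.
\begin{itemize}
\item[(a)] If $B$ embeds continuously in $X$, then the solution map extends from $C^\infty$ to a continuous map $B\to C(\R;Z)$.
\item[(b)] Otherwise the solution map $(C^\infty,\|\cdot\|_B)\to C(\R;\cD')$ is discontinuous at every nonconstant datum.
\end{itemize}
\end{theorem}

In the third result the solution stays in the space of the datum.

\begin{theorem}\label{thY}
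(a) The equation (BO) is globally well-posed in $Y$: the solution map extends from $C^\infty$ to a continuous map $Y\to C(\R;Y)$, each trajectory is bounded in $Y$, and the time-$t$ maps form a group.

(b) Let $B$ be a space of data whose norm is equivalent, on trigonometric polynomials, to a function of $\hat u(0)$ and $(\|\Delta_ju\|)_{j\ge0}$. If the solution map extends continuously from $B$ to $C(\R;\cD')$, then $B\subset Y$.
\end{theorem}

\begin{rem}
The space $Y$ contains $H^{-1/2,\sqrt{\log}}$ strictly: take $|\hat u(n)|^{-2}=\log^2|n|\,\log\log|n|$ for large $|n|$. By the fractional Leibniz rule, $X$ contains $W^{-1/2,p}$ for $2<p<\infty$. By Khinchin's inequality, any element of $H^{-1/2}$ therefore falls almost surely in $X$ once its Fourier modes are given independent random signs.

Theorem \ref{main} also reaches data outside $H^{-1/2}$, since every integrable function that is bounded from above satisfies (ii). On the other hand, $N^{-1}\sum_{|n|\le N}|\hat u(n)|^2\to0$ for $u\in Z$. Hence (i) fails for nonzero multiples of the Dirac mass, and almost surely for white noise.
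\end{rem}

We now describe the gauge. For a function $\ph$ on $\T$ set
$$
\delta\ph(x,y)=\ph(y)-\ph(x),\qquad d\sigma=\frac{dx\,dy}{|e^{ix}-e^{iy}|^2},
$$
so that $\iint|\delta\ph|^2d\sigma=\|\ph\|_{\Hh}^2$. For $\ph\in\Hh$ define
$$
Q(\ph)(x)=\int\frac{e^{\delta\ph}-1-\delta\ph}{|e^{ix}-e^{iy}|^2}\,dy\ge0,\qquad
E(\ph)=\int Q(\ph)=\iint(\cosh\delta\ph-1)\,d\sigma ,
$$
$$
\cM(\ph)=|D|\ph-Q(\ph),\qquad \cM_0(\ph)=\cM(\ph)+E(\ph).
$$
Note that $E(\ph)\ge\frac12\|\ph\|_{\Hh}^2$. We will see that $\cM_0:\Hh\to Z$ is continuous, and that it is a bijection on smooth real functions of mean zero. Since $\cM_0(\ph)=|D|\ph$ to first order, $\Hh$ is the critical space for $\ph$.

\begin{theorem}\label{thflow}
There is a unique continuous map $(t,\ph)\mapsto\Phi_t\ph$ from $\R\times\Hh$ to $\Hh$ such that, for smooth $\ph$, the function $\Phi_t\ph$ is smooth and $\cM_0(\Phi_t\ph)$ is the solution of (BO) with datum $\cM_0(\ph)$. The maps $\Phi_t$ form a group and preserve $E$.
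\end{theorem}

\begin{rem}
Two questions are not settled here. First, the group law is proved for $\ph\in\Hh$ and for $u\in Y$. For a general datum satisfying (ii), we do not show that mollifying again at a later time reproduces the same trajectory. Second, condition (i) concerns all bounded time intervals, and we do not show that convergence on one short interval implies (ii).
\end{rem}

The map $\cM$ is the limiting case, at the bottom of the spectrum, of the transformation of Bock and Kruskal \cite{BK}. That transformation was studied for $u\in H^s$, $s>-1/2$, in \cite{KLV}; see \cite{Sa} for the local theory of a related modified equation. Its link with semiboundedness parallels the description of the range of the Miura map in \cite{KPST}. The dynamics enter through G\'erard's explicit formula \cite{G}. Formulas of this type were used at critical regularity for Calogero-Moser models in \cite{Ba,KLV2}.

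\medskip
\noindent{\it Plan of the paper.} Section 2 contains the facts on the Lax operator that we need. In Section 3 we study the gauge and prove a trace formula at the critical regularity. This gives Theorem \ref{thflow} in Section 4. Section 5 shows that semiboundedness is necessary. Theorems \ref{main}--\ref{thY} are proved in Section 6, and two technical inequalities are proved in the appendix.

\section{Linear estimates}

\subsection{The Lax operator}
For smooth real $u$ let $T_uf=\Pi(uf)$ and $L_u=D-T_u$. This is the self-adjoint operator on $L^2_+$ with form $q_u$. We use the following results of \cite[Theorem 1, Section 2, Proposition 3.1]{GK}. The operator $L_u$ has an orthonormal basis of smooth eigenfunctions $e_n$, with eigenvalues $\lambda(u)=\lambda_0<\lambda_1<\cdots$. They satisfy
\begin{equation}\label{gaps}
\gamma_n:=\lambda_n-\lambda_{n-1}-1\ge0,\qquad \sum_{n\ge1}\gamma_n=-\lambda_0-\hat u(0),
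\end{equation}
\begin{equation}\label{prod}
H(\kappa):=\ip{(L_u+\kappa)^{-1}1}{1}=\frac1{\lambda_0+\kappa}\prod_{n\ge1}\Bigl(1-\frac{\gamma_n}{\lambda_n+\kappa}\Bigr).
\end{equation}
The $\lambda_n$ and the suitably normalized $e_n$ depend continuously on $u\in L^2$. For each $m$, the smooth $u$ with $\gamma_1\cdots\gamma_m\neq0$ are dense in $L^2$, because $\gamma_n=|\zeta_n|^2$ and the Birkhoff map $u\mapsto(\zeta_n)$ is a homeomorphism from mean-zero $L^2$ onto a weighted $\ell^2$ space.

Let now $u(t)$ be a smooth solution, $L=L_{u_0}$ and $W(t)=e^{it(2L+1)}$. Let $U(t)$ be the unitary solution of $U'=i(T_{|D|u}-T_u^2)U$, $U(0)=\mathrm{Id}$, and put $V(t)=U(t)e^{itL^2}$. The identities of \cite[Section 2]{G} read
\begin{equation}\label{V}
V^*L_{u(t)}V=L,\qquad V1=1,\qquad V^*S^*V=W(t)S^* .
\end{equation}
Since $\Pi u=-L_u1$, they give, for $h\in L^2_+$ and $k\ge0$,
\begin{equation}\label{expl}
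\Pi u(t)=V(t)\Pi u_0,\qquad \widehat{V(t)h}(k)=\ip{(W(t)S^*)^kh}{1}.
\end{equation}

The next estimate, proved in the appendix, gives $\|u\|_X\lesssim\|u\|_Y$.

\begin{lem}\label{bil}
There is a constant $C_0$ such that $|(u,|f|^2)|\le C_0[u]_\kappa\ip{(D+\kappa)f}{f}$ for all $\kappa\ge2$, $u\in Y$ and $f\in\cP$.
\end{lem}

\subsection{An expansion of the Fourier coefficients}
For smooth $u_0$ put $\alpha_n=\ip{e_n}{1}$, $\beta_n=\ip{S^*\Pi u_0}{e_n}$ and $M_{np}=\ip{S^*e_p}{e_n}$. For $a\ge0$ and $k\ge1$ set
$$
C_{a,k}=\alpha_a\Bigl(\prod_{n=a}^{a+k-2}M_{n,n+1}\Bigr)\beta_{a+k-1},\qquad \Omega_{a,k}=\sum_{n=a}^{a+k-1}(2\lambda_n+1),
$$
and let $x_k(t)=(C_{a,k}e^{it\Omega_{a,k}})_{a\ge0}\in\ell^1$. The constants in the next two lemmas do not depend on the size of $u_0$.

\begin{lem}\label{expand}
For $k\ge1$ we have $\hat u(t,k)=\Theta_k(t)+R_k(t)$, where
$$
\Theta_k(t)=\sum_{a\ge0}C_{a,k}e^{it\Omega_{a,k}},\qquad
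R_k(t)=\sum_{l=2}^k\ \sum_{\substack{k_1+\dots+k_l=k\\ k_i\ge1}}\Lambda_{k_1,\dots,k_l}\bigl(x_{k_1}(t),\dots,x_{k_l}(t)\bigr).
$$
Here $\Lambda_{k_1,\dots,k_l}$ is an $l$-linear form on $\ell^2$, independent of $t$, of norm at most $C^l$ for an absolute constant $C$.
\end{lem}

\begin{proof}
By \eqref{shift}, $S^*LS=L+1$. Writing $f=SS^*f+\ip f1$, we get $S^*Lf=(L+1)S^*f-\ip f1S^*\Pi u_0$. Hence
\begin{equation}\label{cauchy}
(\lambda_n+1-\lambda_p)M_{np}=\beta_n\alpha_p .
\end{equation}
Thus $M=N+\mathrm{diag}(\beta)\,\Gamma\,\mathrm{diag}(\alpha)$, where $N$ keeps only the entries $M_{n,n+1}$, $\Gamma_{n,n+1}=0$, and $\Gamma_{np}=(\lambda_n+1-\lambda_p)^{-1}$ for $p\ne n+1$.

The $\lambda_n$ are $1$-separated. By the Hilbert inequality of Montgomery and Vaughan \cite{MV}, the matrix with entries $(\lambda_n-\lambda_p)^{-1}$ and zero diagonal has norm at most $\pi$ on $\ell^2$. Its entries differ from those of $\Gamma$ by $O((1+|n-p|)^{-2})$. Therefore $\|\Gamma\|\le C$.

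In the basis $(e_n)$ the operator $W$ is diagonal, and \eqref{expl} gives $\hat u(t,k)=\alpha^TW(MW)^{k-1}\beta$. Expand each factor $M$. The term without $\Gamma$ is $\Theta_k$. In the other terms, consecutive factors $\Gamma$ are separated by a matrix $\mathrm{diag}(\alpha)W(NW)^{j-1}\mathrm{diag}(\beta)$. Its only nonzero entries are the $x_j(t)_a$, in position $(a,a+j-1)$, so its norm is at most $\|x_j(t)\|_{\ell^2}$. The vectors at the two ends of the product are a shift of $x_{k_1}(t)$, and $x_{k_l}(t)$. This is the stated structure.
\end{proof}

\begin{lem}\label{lower}
For $m\ge1$,
$$
|C_{0,m}|\ge2^{-m}\Bigl(\frac{\gamma_m}{1+\gamma_m}\Bigr)^{1/2}\prod_{0<n<m}(1+\gamma_n)^{-1}.
$$
\end{lem}

\begin{proof}
By continuity we may assume $\gamma_1\cdots\gamma_m\ne0$. Then \eqref{cauchy} gives
$$
|C_{0,m}|=\prod_{0\le n<m}|\alpha_n\beta_n|\prod_{0<n<m}\gamma_n^{-1}.
$$
The spectral theorem, and the Schur complement for $L^2_+=\C\oplus SL^2_+$, give
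$$
H(\kappa)=\sum_n\frac{|\alpha_n|^2}{\lambda_n+\kappa},\qquad \frac1{H(\kappa)}=\kappa-\hat u_0(0)-\sum_n\frac{|\beta_n|^2}{\lambda_n+1+\kappa}.
$$
By \eqref{prod}, $H(\kappa)=\lim_{J\to\infty}(\lambda_J+\kappa)^{-1}\prod_{p<J}\bigl(1+(\lambda_p+\kappa)^{-1}\bigr)$. Comparing residues, we find
$$
|\alpha_n|^2=\lim_J\frac1{\lambda_J-\lambda_n}\prod_{p<J,\ p\ne n}\Bigl(1+\frac1{\lambda_p-\lambda_n}\Bigr),
$$
$$
|\beta_n|^2=\lim_J\,(\lambda_J-\lambda_n-1)\prod_{p<J,\ p\ne n}\Bigl(1-\frac1{\lambda_p-\lambda_n}\Bigr).
$$
Put $g_0=1$ and $g_n=\gamma_n/(1+\gamma_n)$. Since $\prod_{j\ge2}(1-j^{-2})=1/2$,
$$
|\alpha_n\beta_n|^2=\prod_{p\ne n}\bigl(1-(\lambda_p-\lambda_n)^{-2}\bigr)\ge\tfrac14\,g_ng_{n+1}.
$$
Multiplying over $0\le n<m$ proves the lemma.
\end{proof}

\section{Gauge transform and nonlinear estimates}

\subsection{Gauge transform}
The following variant of Trudinger's inequality is proved in the appendix.

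\begin{lem}\label{trud}
For complex $\psi\in H^{1/2}$ and $2\le p<\infty$, we have $\|\delta\psi\|_{L^p(\sigma)}\le C\sqrt p\,\|\psi\|_{\Hh}$, with $C$ independent of $p$.
\end{lem}

If $\psi$ has mean zero, Jensen's inequality gives the same bound for $\|\psi\|_{L^p}$. For $\ph\in\Hh$ we define the gauge function
$$
F=F_\ph=\exp(\Pi\ph),\qquad\text{so that}\quad |F|^2=e^\ph,\quad \hat F(0)=1 .
$$
Since $\sum_p(R\sqrt p)^p/p!<\infty$ for all $R$, expanding the exponentials gives the following facts.
\begin{itemize}
\item[(G1)] The maps $\ph\mapsto Q(\ph)\in L^1$ and $\ph\mapsto e^{-\delta\Pi\ph}-1\in L^2(\sigma)$ are Lipschitz on bounded subsets of $\Hh$. Hence so are $E$ and $\cM,\cM_0:\Hh\to Z$.
\item[(G2)] The functions $F_\ph^{\pm1}$ belong to $L^2_+$. They are bounded in each $L^p$, $p<\infty$, when $\ph$ is bounded in $\Hh$. By Rellich's theorem and uniform integrability, $\ph_n\rightharpoonup\ph$ in $\Hh$ implies $F_{\ph_n}^{\pm1}\to F_\ph^{\pm1}$ in $L^p$.
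\end{itemize}
Approximating $h/F$ in $L^4$ by polynomials, for $h\in\cP$, shows that $F\cP$ is dense in $L^2_+$. Moreover, $E-\frac12\|\cdot\|_{\Hh}^2$ is weakly sequentially lower semicontinuous by Fatou's lemma, because $\cosh s-1-s^2/2\ge0$. Consequently:
\begin{itemize}
\item[(G3)] If $\ph_n\rightharpoonup\ph$ in $\Hh$ and $E(\ph_n)\to E(\ph)$, then $\ph_n\to\ph$ strongly.
\end{itemize}

\begin{lem}\label{gauge}
If $\ph\in\Hh$ is smooth, then $L_{\cM(\ph)}$ is nonnegative, its kernel is $\C F$, and
\begin{equation}\label{gsr}
q_{\cM(\ph)}(Fg)=\sum_{j\ge1}\|F\,S^{*j}g\|^2,\qquad g\in\cP .
\end{equation}
Every smooth real $u$ of mean zero equals $\cM_0(\ph)$ for a unique smooth $\ph\in\Hh$, and then $\lambda(u)=-E(\ph)$.
\end{lem}

\begin{proof}
Let $w=e^\ph$. From $|D|g(x)=-2\,\mathrm{p.v.}\!\int\delta g\,|e^{ix}-e^{iy}|^{-2}dy$ we get
$$
\cM(\ph)=\tfrac12\bigl(|D|\ph+w^{-1}|D|w\bigr).
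$$
Let $v$ be smooth and real. Testing against $F\cP$ shows that $L_vF=0$ if and only if $\Pi(\bar FDF-vw)=0$. Now $\bar FDF=wD\Pi\ph=\frac12(Dw+w|D|\ph)$ and $\Pi Dw=\Pi|D|w$. So the condition is $\Pi\bigl(w(\cM(\ph)-v)\bigr)=0$. The function under $\Pi$ is real, hence
\begin{equation}\label{ker}
L_vF_\ph=0\iff v=\cM(\ph).
\end{equation}
Write $q=q_{\cM(\ph)}$ and $Fg=\hat g(0)F+S(FS^*g)$. By \eqref{ker} and \eqref{shift}, $q(Fg)=q(FS^*g)+\|FS^*g\|^2$. Iterating gives \eqref{gsr}. Since $F\cP$ is dense in $\Pi H^{1/2}$, the operator is nonnegative, and its lowest eigenvalue $0$ is simple by \eqref{gaps}.

Let now $u$ be given, and put $p=q_u-\lambda_0\|\cdot\|^2\ge0$. Suppose that the holomorphic extension of $e_0$ vanishes at a point $a$ with $|a|\le1$. Then $e_0=(z-a)g$ with $g\in L^2_+$ smooth and nonzero, and
$$
p(g)+\|g\|^2=p(Sg)=p(e_0+ag)=|a|^2p(g),
$$
which is impossible. So $e_0$ is a multiple of $F_\ph$ for a smooth $\ph\in\Hh$, and $u+\lambda_0=\cM(\ph)$ by \eqref{ker}. Taking means gives $\lambda_0=-E(\ph)$. Uniqueness holds because $F_\ph$ must be the ground state of $L_u$.
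\end{proof}

\subsection{The Lax operator at the critical regularity}
We use \eqref{gsr} as a definition. For $\ph\in\Hh$ and $h\in L^2_+$ put
$$
A_jh=h-F\sum_{0\le n<j}\widehat{h/F}(n)\,z^n,\qquad \fq^\ph(h)=\sum_{j\ge1}\|A_jh\|^2\in[0,\infty].
$$
This is a Dirichlet-type integral of $h/F$ in the sense of Richter \cite{R}. The operators $A_j$ are bounded, so $\fq^\ph$ is a closed form. It is finite on $F\cP$ and vanishes exactly on $\C F$. Let $\cL^\ph\ge0$ be the associated self-adjoint operator. Its kernel determines $\ph$.

Since $A_jS=SA_{j-1}$ and $A_0=\mathrm{Id}$, the form $\fq^\ph$ satisfies \eqref{shift}. The space $F\cP$ is a core for $\fq^\ph$. Indeed, $h-A_Jh\in F\cP$, and the relation $A_jA_J=A_{\max(j,J)}$ gives
$$
\fq^\ph(A_Jh)+\|A_Jh\|^2=(J+1)\|A_Jh\|^2+\sum_{j>J}\|A_jh\|^2 .
$$
If $\fq^\ph(h)<\infty$, the right-hand side tends to $0$ along a sequence of $J$. By \eqref{gsr}, it follows that $\cL^\ph=L_{\cM(\ph)}$ for smooth $\ph$.

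\begin{lem}\label{mosco}
Let $\ph_n\rightharpoonup\ph$ in $\Hh$.
\begin{itemize}
\item[(a)] If $h_n\rightharpoonup h$ in $L^2_+$, then $\fq^\ph(h)\le\liminf\fq^{\ph_n}(h_n)$. If moreover $\fq^{\ph_n}(h_n)$ is bounded, then $h_n\to h$ strongly.
\item[(b)] If $\fq^\ph(h)<\infty$, there are $h_n\in F_{\ph_n}\cP$ with $h_n\to h$ and $\fq^{\ph_n}(h_n)\to\fq^\ph(h)$.
\item[(c)] $\cL^\ph$ has compact resolvent, and $\cL^{\ph_n}\to\cL^\ph$ in the norm resolvent sense.
\end{itemize}
\end{lem}

\begin{proof}
Let $A_j^n$ be the operators attached to $\ph_n$. By (G2), $(\mathrm{Id}-A_j^n)h_n\to(\mathrm{Id}-A_j)h$ strongly for each $j$. Thus $A_j^nh_n\rightharpoonup A_jh$, and Fatou's lemma gives the inequality in (a). Assume now that $\fq^{\ph_n}(h_n)\le K$. Given $J$, for each $n$ there is $1\le j\le J$ with $\|A_j^nh_n\|^2+\|A_jh\|^2\le2K/J$. Therefore $\limsup\|h_n-h\|^2\le4K/J$, and (a) follows.

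For $h=F_\ph g$ with $g\in\cP$, the sequence $h_n=F_{\ph_n}g$ satisfies (b). The general case follows from the core property by a diagonal argument.

Finally, let $g_n\rightharpoonup g$. The function $h_n=(\cL^{\ph_n}+1)^{-1}g_n$ minimizes $\fq^{\ph_n}(h)+\|h\|^2-2\mathrm{Re}\ip{g_n}{h}$, and $\fq^{\ph_n}(h_n)+\|h_n\|^2$ is bounded. By (a) and (b), each weak cluster point of $(h_n)$ is a strong one and minimizes the limit functional. So $h_n\to(\cL^\ph+1)^{-1}g$ strongly. For a constant sequence $\ph_n$ this gives compactness. Since $(g_n)$ is an arbitrary weakly convergent sequence, norm convergence follows.
\end{proof}

In particular the gaps $\gamma_k(\ph)$ of $\cL^\ph$, defined as in \eqref{gaps}, are nonnegative and weakly sequentially continuous on $\Hh$. The next identity says that they account for all of $E$, even for rough $\ph$.

\begin{pro}\label{trace}
For every $\ph\in\Hh$, we have $E(\ph)=\fq^\ph(1)=\sum_{k\ge1}\gamma_k(\ph)$.
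\end{pro}

\begin{proof}
For smooth $\ph$ this follows from $q_{\cM(\ph)}(1)=E(\ph)$ and \eqref{gaps}. In general, take smooth $\ph_n\to\ph$. By Lemma \ref{mosco}(a), $\fq^\ph(1)<\infty$.

Let $g=1/F$ and $c_j(x)=(S^{*j}g)(x)$. Then $\fq^\ph(1)=\int|F|^2\sum_{j\ge1}|c_j|^2$, so $(c_j(x))_j\in\ell^2$ for almost every $x$. The relations $c_j(x)-e^{ix}c_{j+1}(x)=\hat g(j)$ give, as functions of $y$,
$$
(e^{iy}-e^{ix})\sum_{j\ge1}c_j(x)e^{i(j-1)y}=g(y)-g(x).
$$
Parseval's identity in $y$, as for the local Dirichlet integral of \cite{RS}, yields
$$
\fq^\ph(1)=\iint\Bigl|\frac{F(x)}{F(y)}-1\Bigr|^2d\sigma .
$$
By (G1) this is continuous in $\ph$. Hence $\fq^\ph(1)=E(\ph)$.

Next, write \eqref{prod} for $\cL^{\ph_n}$ and $\kappa>0$. Here $\lambda_0=0$, $\lambda_k\ge k$ and $\sum_k\gamma_k(\ph_n)\le K$. Thus $\sum_{k>J}\gamma_k/(\lambda_k+\kappa)\le K/J$ uniformly in $n$. By Lemma \ref{mosco}(c), formula \eqref{prod} therefore holds for $\cL^\ph$, and $\sum_k\gamma_k(\ph)\le K$. It can be written
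$$
\ip{\kappa\cL^\ph(\cL^\ph+\kappa)^{-1}1}{1}=\kappa\Bigl(1-\prod_{k\ge1}\Bigl(1-\frac{\gamma_k}{\lambda_k+\kappa}\Bigr)\Bigr).
$$
As $\kappa\to\infty$, the left-hand side tends to $\fq^\ph(1)$ and the right-hand side to $\sum\gamma_k(\ph)$.
\end{proof}

\section{Global existence and continuity for the gauged flow}

We prove Theorem \ref{thflow}. For smooth $\ph$, let $u$ be the solution with datum $\cM_0(\ph)$. Lemma \ref{gauge} defines a unique smooth $\Phi_t\ph$ such that $u(t)=\cM_0(\Phi_t\ph)$. By \eqref{V}, $E$ and all the $\gamma_k$ are conserved. Moreover $V(t)F_\ph$ is a ground state of $L_{u(t)}$ with mean one, so it equals $F_{\Phi_t\ph}$. By \eqref{expl},
\begin{equation}\label{Ft}
\widehat{F_{\Phi_t\ph}}(k)=\ip{(e^{it(2L+1)}S^*)^kF_\ph}{1},\qquad L=\cL^\ph-E(\ph).
\end{equation}

Let now $\ph\in\Hh$, let $\ph_n\to\ph$ be smooth, and let $t_n\to t$. The sequence $\Phi_{t_n}\ph_n$ is bounded in $\Hh$ because $E$ is conserved. Let $\eta$ be the weak limit of a subsequence.

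Resolvent convergence implies strong convergence of the unitary groups, locally uniformly in time. By Lemma \ref{mosco}(c) and (G2), the Fourier coefficients of $F_\eta$ are thus given by the right-hand side of \eqref{Ft}. So $\eta=\log|F_\eta|^2$ depends only on $(t,\ph)$. We call it $\Phi_t\ph$. By weak continuity of the gaps,
$$
\gamma_k(\eta)=\lim\gamma_k(\Phi_{t_n}\ph_n)=\lim\gamma_k(\ph_n)=\gamma_k(\ph).
$$
Proposition \ref{trace} then gives $E(\eta)=E(\ph)=\lim E(\Phi_{t_n}\ph_n)$. By (G3), $\Phi_{t_n}\ph_n\to\Phi_t\ph$ strongly.

This holds for all such sequences, so the extended map is jointly continuous. Uniqueness and the group law follow by density. This proves Theorem \ref{thflow}, and \eqref{Ft} holds on all of $\Hh$. By (G1), the map $\ph\mapsto\cM_0(\Phi_t\ph)$ is continuous from $\Hh$ to $C(\R;Z)$, and each trajectory is bounded in $Z$. \qed

\medskip
We will also need the equation satisfied by the gauge. For a smooth solution, $F=V(t)F_\ph$ satisfies
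$$
F_t=i(T_{|D|u}-T_u^2+L_u^2)F=i(D^2-2DT_u+2T_{D\Pi u})F .
$$
Since $T_uF=DF-\lambda_0F$, this is $F_t=iF_{xx}+2\lambda_0F_x+2(\Pi u)_xF$. Hence $u=\cM_0(\Phi_t\ph)$ and $\psi=\Pi\Phi_t\ph$ satisfy
\begin{equation}\label{eqpsi}
2\,\Pi u_x=\psi_t-i\psi_{xx}-i\psi_x^2+2E(\ph)\psi_x .
\end{equation}
As $\psi$ has only positive modes, each Fourier coefficient of $\psi_x^2$ involves finitely many coefficients of $\psi$. (This feature of products of positive modes is also exploited in \cite{KLV}.) By continuity, \eqref{eqpsi} holds for every $\ph\in\Hh$, mode by mode in $\cD'(\R_t)$.

\section{Necessity of the lower bound}

\begin{pro}\label{nec}
Let $(u_0^\e)_{0<\e\le1}$ be smooth real data which depend continuously on $\e$ in $L^\infty$. Assume that the solutions $u^\e$ converge in $C(\R;\cD')$ to a limit $u$, and that $u(0)$ is not constant. Then $\liminf_{\e\to0}\lambda(u_0^\e)>-\infty$.
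\end{pro}

\begin{proof}
We use the notation of Lemma \ref{expand} with a superscript $\e$. Note that $\|x_k(t)\|_{\ell^2}$ and $\|x_k(t+h)-x_k(t)\|_{\ell^2}$ do not depend on $t$. Since $\Omega_{a+1,k}-\Omega_{a,k}\ge2$, Ingham's inequality \cite{I} gives
\begin{equation}\label{ing}
\Bigl\|\sum_ac_ae^{it\Omega_{a,k}}\Bigr\|_{L^2(I)}\sim\|c\|_{\ell^2}
\end{equation}
on every interval $I$ of length $2\pi$, with absolute constants.

\emph{Step 1: some eigenvalue of fixed index stays bounded below.} Let $k\ge1$ be the least index such that $\hat u(\cdot,k)\not\equiv0$. If $x_1^\e,\dots,x_{j-1}^\e$ tend to $0$ in $\ell^2$, then $R_j^\e\to0$ uniformly on $\R$. If in addition $j<k$, then $\Theta_j^\e\to0$ locally uniformly, and $x_j^\e\to0$ by \eqref{ing}. By induction, $\Theta_k^\e\to\hat u(\cdot,k)$ locally uniformly.

By \eqref{ing}, $\Theta_k^\e$ is bounded in $L^2(I)$ uniformly in $I$ and in small $\e$. So the convergence also holds in $\mathcal S'(\R)$. Choose $\omega$ in the support of the Fourier transform of $\hat u(\cdot,k)$. Then the distance from $\omega$ to $\{\Omega^\e_{a,k}:a\ge0\}$ tends to $0$.

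For all small $\e$ there is thus a unique $a=a(\e)$ with $|\Omega^\e_{a,k}-\omega|<1/2$. The eigenvalues are continuous in $\e$, so $a(\e)$ is locally constant, hence constant. With $N=a+k-1$ we have $k(2\lambda_N^\e+1)\ge\Omega_{a,k}^\e$. Therefore $\lambda_N^\e$ is bounded below.

\emph{Step 2: equicontinuity.} Fix a sequence $\e_n\to0$. We claim that for each $j$ the maps $x_j^{\e_n}:\R\to\ell^2$ are uniformly bounded and equicontinuous. If this holds for smaller indices, the $R_j^{\e_n}$ are uniformly bounded and equicontinuous. On compact intervals the same is true of the convergent sequence $\hat u^{\e_n}(\cdot,j)$, hence of $\Theta_j^{\e_n}$. Applying \eqref{ing} to $\Theta_j^{\e_n}$ and to $\Theta_j^{\e_n}(\cdot+h)-\Theta_j^{\e_n}$ proves the claim.

\emph{Step 3: conclusion.} Suppose that $\lambda_0^{\e_n}\to-\infty$. By Step 1, $\gamma_1^{\e_n}+\dots+\gamma_N^{\e_n}\to\infty$. Along a subsequence there is $m\le N$ such that $\gamma_m^{\e_n}\to\infty$ while the gaps of smaller index stay bounded. Then $\Omega_{0,m}^{\e_n}\to-\infty$, and $|C_{0,m}^{\e_n}|\ge c>0$ by Lemma \ref{lower}. For $h_n=\pi/|\Omega_{0,m}^{\e_n}|\to0$ we obtain
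$$
\|x_m^{\e_n}(h_n)-x_m^{\e_n}(0)\|_{\ell^2}\ge2c ,
$$
which contradicts Step 2.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{thX} and \ref{thY}}

The Galilean transform $u\mapsto u(t,x-2ct)+c$ preserves (BO), and translations form a strongly continuous group of isometries of $Z$. In Theorems \ref{main} and \ref{thX}(a) we may therefore assume that all data have mean zero.

\subsection{Proof of Theorem \ref{main}}
Put $\lambda=\lambda(u_0)$ and $\lambda^\e=\lambda(\rho_\e*u_0)$. Testing on a fixed polynomial shows that $\limsup\lambda^\e\le\lambda$. By Proposition \ref{nec}, (i) implies $\lambda>-\infty$, the case of constant $u_0$ being trivial. Conditions (ii) and (iii) include this inequality, so we assume it from now on.

Let $p=q_{u_0}-\lambda\|\cdot\|^2\ge0$ and $p_\e=q_{\rho_\e*u_0}-\lambda\|\cdot\|^2$. For smooth $h\in L^2_+$, convexity of $p$ gives
\begin{equation}\label{jensen}
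p_\e(h)=\int\rho_\e(y)\,p\bigl(h(\cdot+y)\bigr)\,dy\ge p(\rho_\e*h)\ge0 .
\end{equation}
Hence $\lambda^\e\ge\lambda$, and so $\lambda^\e\to\lambda$. Write $\rho_\e*u_0=\cM_0(\ph^\e)$. Then $E(\ph^\e)=-\lambda^\e\le-\lambda$, so $\ph^\e$ is bounded in $\Hh$. On smooth functions, $\fq^{\ph^\e}=p_\e-(\lambda^\e-\lambda)\|\cdot\|^2$.

\medskip\noindent\emph{Step 1: the weak limit of $\ph^\e$.} Let $\bar p$ be the lower semicontinuous envelope in $L^2_+$ of $p|_{\cP}$. It is the closure of the regular part of $p$ in the sense of Simon \cite{Si}. Replacing $\cP$ by the smooth functions of $L^2_+$ does not change $\bar p$.

Suppose that $\ph^{\e_n}\rightharpoonup\ph$ with $\e_n\to0$. Lemma \ref{mosco}(a) gives $\fq^\ph\le p$ on $\cP$, hence $\fq^\ph\le\bar p$. Conversely, let $h$ and $h_n$ be as in Lemma \ref{mosco}(b). Then $\rho_{\e_n}*h_n\to h$, and \eqref{jensen} gives $\bar p(h)\le\fq^\ph(h)$. So $\fq^\ph=\bar p$. This determines $\ph$ from $u_0$ alone. Therefore $\ph^\e\rightharpoonup\ph$ as $\e\to0$, and $\ph$ is independent of the mollifier.

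\medskip\noindent\emph{Step 2: the defect measure.} Passing to the limit in $\rho_\e*u_0+\lambda^\e=|D|\ph^\e-Q(\ph^\e)$, we find in $\cD'$
$$
\nu:=\cM(\ph)-u_0-\lambda=\lim_{\e\to0}Q(\ph^\e)-Q(\ph).
$$
By Fatou's lemma, $\nu$ is a nonnegative measure. Its mass is $m=-\lambda-E(\ph)$. We claim that
\begin{equation}\label{sing}
\nu\in Z\ \Longrightarrow\ \nu=0 .
\end{equation}

By Lemma \ref{gauge} and (G1), $q_{\cM(\ph)}\ge0$. Averaging over translations gives $q_{\rho_\e*\cM(\ph)}\ge0$. Since $p_\e(h)=q_{\rho_\e*\cM(\ph)}(h)+(\rho_\e*\nu,|h|^2)$, the choice $h=F_{\ph^\e}$ yields
$$
\int\rho_\e*e^{\ph^\e}\,d\nu\le p_\e(F_{\ph^\e})=(\lambda^\e-\lambda)\|F_{\ph^\e}\|^2\longrightarrow0 .
$$
Put $\eta_\e=\rho_\e*\ph^\e$. By Jensen's inequality, $d_\e:=\int e^{\eta_\e}d\nu\to0$. Choose $K_\e\to\infty$ with $e^{K_\e}d_\e\to0$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, and set $\theta_\e=\chi(\eta_\e/K_\e)$. On one hand,
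$$
0\le m-(\nu,\theta_\e)\le\nu\{\eta_\e>-K_\e\}\le e^{K_\e}d_\e\longrightarrow0 .
$$
On the other hand, $0\le\theta_\e\le1$ and $\|\theta_\e\|_{H^{1/2}}\lesssim\|\eta_\e\|_{H^{1/2}}/K_\e\to0$. So $(v,\theta_\e)\to0$ for every $v\in H^{-1/2}+L^1$. This proves \eqref{sing}.

\medskip\noindent\emph{Step 3: (ii) and (iii) are both equivalent to $\nu=0$.} For (ii) this follows from \eqref{sing}, because $\cM(\ph)\in Z$. For (iii), recall that $p$ is closable if and only if $p=\bar p$ on $\cP$. The form $r=p-\fq^\ph$ is nonnegative on $\cP$. By \eqref{shift} and Proposition \ref{trace}, $r(z^n)=r(1)=m$ for all $n\ge0$. By the Cauchy-Schwarz inequality, $r=0$ if and only if $m=0$.

\medskip\noindent\emph{Step 4: $\nu=0$ implies (i).} If $m=0$, then $E(\ph^\e)\to E(\ph)$, so $\ph^\e\to\ph$ strongly by (G3). By Section 4, $u^\e=\cM_0(\Phi_t\ph^\e)$ converges in $C(\R;Z)$ to $\cM_0(\Phi_t\ph)$. This limit is bounded in $Z$ and independent of the mollifier.

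\medskip\noindent\emph{Step 5: (i) implies $\nu=0$.} Let $u=\lim u^\e$. By Lemma \ref{mosco}(c), $\cL^{\ph^\e}-E(\ph^\e)$ converges in the resolvent sense to $\cL^\ph-E(\ph)-m$. By \eqref{Ft} and (G2), the bounded family $\Phi_t\ph^\e$ therefore converges weakly, for each $t$, to $(\Phi_t\ph)(\cdot-2mt)$. Put
$$
\psi(t)=(\Pi\Phi_t\ph)(\cdot-2mt),\qquad v(t)=\cM_0(\Phi_t\ph)(\cdot-2mt).
$$
We pass to the limit in \eqref{eqpsi} for $\ph^\e$, mode by mode, using dominated convergence in $t$. This gives
$$
2\,\Pi u_x=\psi_t-i\psi_{xx}-i\psi_x^2+2(E(\ph)+m)\psi_x .
$$
By \eqref{eqpsi} for $\ph$, the right-hand side also equals $2\,\Pi v_x$. Both $u$ and $v$ are real, of mean zero and continuous in time, so $u=v$. At $t=0$ we get $u_0=\cM_0(\ph)$. Thus $\nu$ is the constant $m$, and $\nu=0$ by \eqref{sing}. \qed

\subsection{Proof of Theorem \ref{thX}}
(a) It suffices to show that the solutions converge in $C(\R;Z)$ whenever smooth data $u_0^n=\cM_0(\ph_n)$ converge in $X$ to some $u_0$. Fix $N$ such that $\|u_0^n-u_0^N\|_X\le1/2$ for $n\ge N$. For these $n$,
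$$
q_{u_0^n}(h)+(1+\|u_0^N\|_{L^\infty})\|h\|^2\ge\tfrac12\|h\|_{H^{1/2}}^2 .
$$
Moreover $q_{u_0^n}\to q_{u_0}$ in the norm of bounded forms on $\Pi H^{1/2}$. Hence $q_{u_0}$ extends to a closed form on $\Pi H^{1/2}$, and $L_{u_0^n}$ converges in the norm resolvent sense to the associated operator $L$. In particular $E(\ph_n)=-\lambda(u_0^n)\to-\lambda(u_0)$.

By Lemma \ref{mosco}(c), any weak cluster point $\ph$ of $(\ph_n)$ satisfies $\cL^\ph=L-\lambda(u_0)$. So $\ph$ is unique, and $E(\ph)=\fq^\ph(1)=-\lambda(u_0)$ by Proposition \ref{trace}. By (G3), $\ph_n\to\ph$ strongly. Section 4 gives the conclusion.

(b) There are smooth $v_n$ with $\|v_n\|_B\to0$ and $\|v_n\|_X\to\infty$. The norm of a Hermitian form can be computed on the diagonal. After changing the sign of $v_n$ if necessary, we thus find $f_n\in\cP\setminus\{0\}$ and $K_n\to\infty$ with $(v_n,|f_n|^2)\ge K_n\|f_n\|_{H^{1/2}}^2$.

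Let $g$ be smooth and nonconstant. For large $n$, $\lambda(g+v_n)\le\|g\|_{L^\infty}-K_n$. Let $u_0^\e$ be the piecewise affine path with $u_0^{1/n}=g+v_n$. It tends to $g$ in $B$. By Proposition \ref{nec}, the corresponding solutions do not converge in $C(\R;\cD')$. \qed

\subsection{Proof of Theorem \ref{thY}}
(a) We use the conserved quantity of \cite{Tal,KLV},
$$
G_u(\mu)=\ip{(L_u+\mu)^{-1}\Pi u}{\Pi u}.
$$
Its conservation for smooth solutions follows from \eqref{V} and \eqref{expl}. If $C_0[u]_\kappa\le1/2$, Lemma \ref{bil} gives $\frac12(D+\mu)\le L_u+\mu\le\frac32(D+\mu)$ for $\mu\ge\kappa$. Hence
\begin{equation}\label{Gb}
\tfrac13b_u(\mu)\le G_u(\mu)\le2b_u(\mu),\qquad\mu\ge\kappa .
\end{equation}

Let smooth data $u_0^n$ converge in $Y$. Then $\sup_n[u_0^n]_\kappa\to0$ as $\kappa\to\infty$. Fix $\kappa$ such that $C_0[u_0^n]_\kappa\le1/6$ for all $n$. As long as $C_0[u^n(t)]_\kappa\le1/2$, \eqref{Gb} gives
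\begin{equation}\label{apriori}
[u^n(t)]_N\le\sqrt6\,[u_0^n]_N\qquad\text{for all }N\ge\kappa .
\end{equation}
In particular $C_0[u^n(t)]_\kappa\le\sqrt6/6<1/2$. The norm $[\cdot]_\kappa$ is dominated by the $L^2$ norm, so it is continuous along smooth solutions. Therefore \eqref{apriori} holds for all $t\in\R$. This bounds $u^n(t)$ in $Y$, since $[\cdot]_\kappa$ is an equivalent norm on $Y$.

Let $P_{>N}$ be the projection on the modes $|n|>N$. Treating the cases $\mu\le N$ and $\mu\ge N$ separately, we get $\|P_{>N}u\|_Y^2\le2[u]_N^2$. This shows that trigonometric polynomials are dense in $Y$, so $Y\subset X$. Together with \eqref{apriori} it also gives
$$
\sup_{n}\sup_{t\in\R}\|P_{>N}u^n(t)\|_Y\longrightarrow0\qquad\text{as }N\to\infty .
$$
By Theorem \ref{thX}(a), each Fourier coefficient of $u^n$ converges locally uniformly in time. Thus $u^n$ converges in $C(\R;Y)$. This gives the continuous extension, and the group law follows by density.

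(b) By Theorem \ref{thX}(b), $\|\cdot\|_X\lesssim\|\cdot\|_B$. Let $u$ be a real trigonometric polynomial. Put
$$
s_j=2^{-(j+1)/2}\|\Delta_ju\|,\qquad u^\sharp=\hat u(0)+\sum_{j\ge0}s_j\sum_{2^j\le|n|<2^{j+1}}e^{inx}.
$$
Then $\|\Delta_ju^\sharp\|=\|\Delta_ju\|$ for all $j$, so $\|u^\sharp\|_X\lesssim\|u\|_B$. For $J\ge1$ let $\tau_J=\sum_{j\ge J}s_j^2$ and
$$
f=\sum_{1\le n\le2^{J-1}}\frac{z^n}n,\qquad g=\sum_{j\ge J}2^{-j}s_j\sum_{3\cdot2^{j-1}\le n<2^{j+1}}z^n .
$$
We have $\|f\|_{H^{1/2}}^2\sim J$, $\|g\|_{H^{1/2}}^2\sim\tau_J$ and
$$
(u^\sharp,f\bar g)=\frac{\tau_J}2\sum_{1\le n\le2^{J-1}}\frac1n\sim J\tau_J .
$$
Hence $J\tau_J\lesssim\|u\|_B^2$. The mean and $\tau_0$ are controlled through $\|u\|_{H^{-1/2}}\lesssim\|u\|_X$. By \eqref{Ynorm}, $\|u\|_Y\lesssim\|u\|_B$, and $B\subset Y$ by density. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{bil}}
Let $\mu_j=2^j\kappa$. Write $f=\sum_{j\ge0}f_j$, where $f_0$ carries the modes $n<\mu_0$ and $f_j$ the modes $\mu_{j-1}\le n<\mu_j$. Put
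$$
a_j=\mu_j^{1/2}\|f_j\|,\qquad \Sigma_j=\sum_{i\le j}a_i,\qquad w_j^2=\mu_j^{-1}\sum_{|n|\le\mu_j}|\hat u(n)|^2 .
$$
Then $\sum a_j^2\lesssim\ip{(D+\kappa)f}{f}$ and $\|f_j\|_{L^\infty}\lesssim a_j$. For $i\le j$, the product $f_j\bar f_i$ has only modes $|n|\le\mu_j$. Hence
\begin{equation}\label{para}
|(u,|f|^2)|\lesssim\sum_jw_ja_j\Sigma_j .
\end{equation}
Summing a geometric series gives $\sum_{j\ge i}w_j^2\le4b_u(\mu_i)\lesssim[u]_\kappa^2/(i+1)$. Since $\Sigma_j^2\le2\sum_{i\le j}a_i\Sigma_i$, we obtain
$$
\sum_jw_j^2\Sigma_j^2\lesssim[u]_\kappa^2\sum_ia_i\frac{\Sigma_i}{i+1}\lesssim[u]_\kappa^2\sum_ia_i^2 ,
$$
where the last step uses the Cauchy-Schwarz and Hardy inequalities. Applying the Cauchy-Schwarz inequality in \eqref{para} completes the proof. \qed

\subsection{Proof of Lemma \ref{trud}}
Put $c_j=2^{j/2}\|\Delta_j\psi\|$ and $\omega_k=\sup_{|h|\le\pi2^{-k}}\|\psi(\cdot+h)-\psi\|_{L^p}$. A dyadic decomposition in $y-x$ gives $\|\delta\psi\|_{L^p(\sigma)}^p\lesssim\sum_{k\ge0}2^k\omega_k^p$.

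Interpolation between $L^2$ and $L^\infty$ gives $\|\Delta_jg\|_{L^p}\le2^{(j+1)(1/2-1/p)}\|\Delta_jg\|$. Applying this to $g=\psi(\cdot+h)-\psi$, we get, uniformly in $p\ge2$,
$$
2^{k/p}\omega_k\lesssim\sum_{j\ge0}d_{j-k}\,c_j,\qquad d_l=2^{-l/p}\min(1,2^l).
$$
Let $1/r=1/2+1/p$. Since $d_l\le1$ and $\sum_ld_l\lesssim p$, we have $\|d\|_{\ell^r}\lesssim p^{1/2+1/p}\lesssim\sqrt p$. Young's inequality $\ell^r*\ell^2\subset\ell^p$ gives the result. \qed

\end{document}
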